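\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\hr}{\par\noindent\rule[0.5ex]{\columnwidth}{1pt}\par}
\newenvironment{method}[1]{\medskip\hr\noindent\textbf{#1}\hr\noindent\ignorespaces}{\hr\medskip}
\allowdisplaybreaks

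\title{A Low-Rank Conic Frank--Wolfe-Based Method for\\ Optimal Euclidean Embeddings in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Whereas HALLaR+ (Aguirre et al.\ 2026) uses a conic Frank--Wolfe step to dispense with a trace bound, this work uses such a step to dispense with the extreme eigenvector, which it replaces by a Lipschitz function on a graph. The resulting randomized method, Lip-CFW, solves semidefinite programs that constrain squared Euclidean distances along the edges of a graph. It measures the error on each edge relative to the length of that edge, and its running time is nearly linear in the size of the input. As the main consequence, it is shown that any $n$-point metric space can be embedded into Euclidean space with distortion within a factor $1+\eps$ of the least possible in $\tO(n^2\eps^{-5/2})$ operations, where the aspect ratio enters only through logarithms. For fixed $\eps\le1/4$ this is optimal up to logarithmic factors, while the earlier bounds known to us are at least cubic in $n$. A nearly linear time algorithm for maximum variance unfolding also follows.
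\end{abstract}

\section{Introduction}

This paper develops a Frank--Wolfe (FW) method, Lip-CFW, that computes a nearly optimal Euclidean embedding of a finite metric space $(V,\dist)$ in time nearly linear in the size of its distance matrix. The \emph{distortion} of an injective map $f:V\to\R^r$ is the ratio between the largest and the smallest of the numbers $\|f(u)-f(v)\|/\dist(u,v)$, $u\ne v$. The least distortion over all $r$ and $f$ is denoted by $c_2(V)$. Linial, London and Rabinovich \cite{LLR} showed that $c_2(V)^{-2}$ is the optimal value of the semidefinite program (SDP)
\begin{equation}\label{eq:llr}
\max\left\{\zeta:\ \zeta\le\frac{X_{uu}+X_{vv}-2X_{uv}}{\dist(u,v)^2}\le1\ \ \forall\,u\ne v,\quad X\succeq0\right\},
\end{equation}
whose matrix variable has order $n=|V|$. This placed the problem in polynomial time. It left open whether a fixed relative accuracy can be reached in about the $n^2$ operations needed to read the input.

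The obstacle for first-order methods is that \eqref{eq:llr} has no useful trace bound. Even for the uniform metric, an optimal $X$ has trace of order $n$, and a rank-one matrix with that trace can violate a constraint by a factor of order $n$. If the distances occupy several scales, this factor also grows polynomially with their spread.

\vspace{3mm}
\noindent\textbf{Approach and relation to HALLaR+.}
The HALLaR+ method of Aguirre, Monteiro and Sujanani \cite{AMS} solves SDPs without a trace bound through steps of the form
\begin{equation}\label{eq:conic}
X^+=aX+\omega xx^\top,\qquad a\ge0,\quad \omega\ge0,
\end{equation}
where $x$ is a minimum eigenvector of the gradient. Since $a$ and $\omega$ are independent, complementarity and dual feasibility can be tested separately. A bound on a sublevel set then plays the role of the diameter of the feasible region. We take this idea from \cite{AMS} and use it for another purpose.

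In a classical FW step the two coefficients are tied, and the progress is a difference of two terms. Losing a constant factor in one of them can cancel all of it. With \eqref{eq:conic}, either shrinking $X$ makes progress, or the term coming from $x$ makes progress by itself. In the second case it suffices to capture a $1/\mathrm{polylog}$ fraction of that term. This slack allows us to require that $x$ be a \emph{$1$-Lipschitz function} on $V$, so that no step disturbs any constraint by much. Correspondingly, the sublevel set is bounded in the Lipschitz norm, and the trace never appears. A suitable $x$ is found in two steps:
\begin{enumerate}[label=\roman*),leftmargin=*,itemsep=0pt]
\item a sparse multiscale change of variables $x=F\xi$ replaces the Lipschitz ball by a cube, at a polylogarithmic loss;
\item a point of the cube on which an indefinite quadratic form is large is obtained from polylogarithmically many convex proximal problems with Gaussian data.
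\end{enumerate}

\vspace{3mm}
\noindent\textbf{Our results.}
Theorem~\ref{thm:main} shows that Lip-CFW solves linear inequalities on the squared edge lengths of a graph with $m$ edges using $\tO(\eps^{-2})$ steps of the form \eqref{eq:conic}. Each step costs $\tO(m\eps^{-1/2})$ operations and one pass over the constraints. Theorem~\ref{thm:dist} deduces that an embedding with distortion at most $(1+\eps)c_2(V)$ can be found in $\tO(n^2\eps^{-5/2})$ operations, and that $\Omega(n^2)$ operations are necessary. This determines the complexity of the problem for every fixed $\eps\le1/4$, up to logarithmic factors. Theorem~\ref{thm:mvu} solves the maximum variance unfolding SDP to relative accuracy $\eps$ in $\tO(m\eps^{-5/2}+n\eps^{-9/2})$ operations.

\vspace{3mm}
\noindent\textbf{Related works.}
The closest earlier result is the multiplicative weights algorithm of Arora, Hazan and Kale \cite{AHK} for the embedding SDP. Its running time is cubic in $n$ and polynomial in the ratio between the average and the smallest squared distance. Interior-point methods reach high accuracy at a higher cost. For $\Theta(n^2)$ constraints, the bound of \cite{HJSTZ} is that of multiplying two matrices of order $n^2$, and hence is at least $n^4$; see also \cite{SZ} for recent work on these methods. We know of no earlier subcubic bound for \eqref{eq:llr}.

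Problem \eqref{eq:llr} has both packing and covering constraints. Solvers that are independent of the width are known for pure packing SDPs \cite{ALO}, and \cite{JLMSST} lists their extension to covering and mixed SDPs as a key open problem. The eigenvector-based methods of \cite{EMN} treat pure packing or covering with an iteration bound that is at least linear in $n$. We treat the case in which the constraints are distances, and make no claim about general positive SDPs.

Several of our tools have earlier sources. The conic step goes back to Laue \cite{Laue} and Duchi et al.\ \cite{DHNY}, and its tolerance of weak oracles is familiar from Temlyakov's greedy algorithm with free relaxation \cite{Tem}. Step i) is essentially the preconditioner for undirected transshipment introduced by Sherman \cite{She} and improved in \cite{ASZ,Li,RGHZL}. Our version follows the scale-by-scale scheme of \cite{RGHZL}, with partitions of unity as in \cite{LN} and exponential shifts as in \cite{MPX,EN}. We prove it because we need it for vector-valued maps. The guarantee in step ii) is a weaker form of that of Charikar and Wirth \cite{CW}. With a larger power of $1/\eps$, it could be derived from the solvers for diagonally constrained SDPs in \cite{AK,LP}. We use instead a direct procedure whose analysis rests on Stein's identity \cite{Stein}.

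\vspace{3mm}
\noindent\textbf{Structure of the paper.}
Section~\ref{sec:frame} states the class of SDPs and analyzes a conic FW framework for it. Section~\ref{sec:method} implements the framework and proves the main complexity bound. Section~\ref{sec:app} applies it to least-distortion embeddings and maximum variance unfolding, and Section~\ref{sec:end} lists what remains open. Appendices~\ref{app:frame} and~\ref{app:gpo} carry out steps i) and ii), respectively.

\subsection{Basic definitions and notation}

The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the spectral norm of a matrix, and $\inner XY=\tr(XY)$ for symmetric matrices. Inequalities, powers and the positive part $(\cdot)_+$ act on vectors entrywise. We write $\one$ for the all-ones vector, $\diag(X)$ for the diagonal of $X$, $\Diag(d)$ for the diagonal matrix with diagonal $d$, and $\nnz(A)$ for the number of nonzero entries of $A$.

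Running times count operations on real numbers, including elementary functions and draws of standard random variables. The notation $\tO(\cdot)$ hides a fixed power of the logarithm of the input size, of the aspect ratio $\Delta$, of $1/\eps$, and of $1/\eta$, where $\eta\in(0,1)$ is the failure probability.

\section{The distance SDP and a conic FW framework}\label{sec:frame}

This section reduces the distance SDP to a sequence of searches for a Lipschitz function. Subsection~\ref{ss:prob} describes the problem, Subsection~\ref{ss:cfw} gives the framework and its iteration bound, and Subsection~\ref{ss:cfwproof} proves that bound.

\subsection{The SDP problem and assumptions}\label{ss:prob}

Let $G=(V,E)$ be a connected graph with $n\ge2$ vertices and $m$ edges, possibly parallel, with lengths $\ell_e\in[1,\Delta]$. Let $\dist$ be its shortest-path metric. Define $B\in\R^{m\times n}$ and the linear map $\cD$ by
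\[
(Bx)_e:=\frac{x_u-x_v}{\ell_e}\quad(e=uv),\qquad \cD(X):=\diag(BXB^\top).
\]
If $X=UU^\top$ and $U_u$ is the $u$-th row of $U$, then $\cD(X)_e=\|U_u-U_v\|^2/\ell_e^2$. Hence $\cD(X)\le\one$ holds exactly when $u\mapsto U_u$ is $1$-Lipschitz with respect to $\dist$. Given $A\in\R^{M\times m}$ and $b\in\R^M$, the \emph{distance SDP} is
\begin{equation}\label{eq:P}
\text{find }X\succeq0\ \text{ such that }\ A\,\cD(X)\le b.
\end{equation}

\begin{assumption}\label{as:1}
Every row of $A$ is nonzero and has $\ell_1$-norm at most one, and $b\in[-1,1]^M$.
\end{assumption}
\begin{assumption}\label{as:2}
The first $m$ inequalities of \eqref{eq:P} are $\cD(X)\le\one$.
\end{assumption}
\begin{definition}
A matrix $X\succeq0$ is an $\eps$-solution of \eqref{eq:P} if $A\,\cD(X)\le b+\eps\one$.
\end{definition}

For example, \eqref{eq:P} can prescribe $\|U_u-U_v\|=\ell_{uv}$ on all edges, which is Euclidean distance matrix completion. An $\eps$-solution then reproduces every prescribed squared distance within a factor $1\pm\eps$, however short the edge is.

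\subsection{CFW Framework}\label{ss:cfw}

Let $p:=\max\{2,\lceil\ln M\rceil\}$, so that $M^{1/p}\le3$, and measure infeasibility by
\[
\nu(X):=\|(A\,\cD(X)-b)_+\|_p .
\]
The conic FW (CFW) framework decreases $\nu$ over the whole positive semidefinite cone.

\begin{method}{CFW Framework}
\textbf{Input}: tolerance $\eps\in(0,1)$ and quality parameter $\theta\in(0,1]$.

\noindent\textbf{Output}: an $\eps$-solution of \eqref{eq:P}, or failure.
\begin{itemize}[leftmargin=2em]
\item[\bf0.] Set $X_0=0$ and $k=0$.
\item[\bf1.] Compute $r_k=(A\,\cD(X_k)-b)_+$ and $\nu_k=\|r_k\|_p$. \textbf{If} $\nu_k\le\eps$, output $X_k$ and \textbf{stop}. Otherwise, set $y_k=(r_k/\nu_k)^{p-1}$ and $w_k=A^\top y_k$.
\item[\bf2.] \textbf{If} $\inner{w_k}{\cD(X_k)}\ge\nu_k/2$, set $x_k=0$ and $(\hat a,\hat\omega)=(1-\nu_k^2/(288p),\,0)$, and go to Step~4.
\item[\bf3.] Search for $x_k\in\R^n$ such that
\begin{equation}\label{eq:atom}
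\cD(x_kx_k^\top)\le\one,\qquad\inner{w_k}{\cD(x_kx_k^\top)}\le-\theta\nu_k .
\end{equation}
\textbf{If} none is found, \textbf{stop} with failure. Otherwise, set $(\hat a,\hat\omega)=(1,\,\theta\nu_k^2/(9p))$.
\item[\bf4.] Choose $X_{k+1}=a_kX_k+\omega_kx_kx_k^\top$ with $a_k,\omega_k\ge0$ and $\nu(X_{k+1})\le\nu(\hat aX_k+\hat\omega x_kx_k^\top)$. Set $k\gets k+1$ and go to Step~1.
\end{itemize}
\end{method}

Step~2 is a complementarity test and Step~3 is a weak test of dual feasibility. Step~4 admits the exact two-dimensional search of \cite{AMS}, but the trial pair $(\hat a,\hat\omega)$ is enough for our bounds. Every step adds at most one column to a factor of the iterate.

\begin{theorem}\label{thm:cfw}
Let $T:=\lceil576p/(\theta\eps)^2\rceil$. The CFW framework has the following properties:
\begin{itemize}
\item[(a)] its iterates satisfy $\nu_k\le3$, $\cD(X_k)\le4\cdot\one$ and $\|w_k\|_1\le3$;
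\item[(b)] it reaches Step~2 at most $T$ times, and any matrix it outputs is an $\eps$-solution;
\item[(c)] if $X_*$ solves \eqref{eq:P}, then $\inner{w_k}{\cD(X_*)}\le-\nu_k/2$ whenever Step~3 is reached.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:cfw}}\label{ss:cfwproof}

The first lemma bounds the curvature of $\nu^2$ in terms of the edge lengths alone.

\begin{lemma}\label{lem:smooth}
If iteration $k$ reaches Step~2, then $\|w_k\|_1\le3$ and, for every $X\succeq0$,
\begin{equation}\label{eq:smooth}
\nu(X)^2\le\nu_k^2+2\nu_k\inner{w_k}{\cD(X-X_k)}+9p\,\|\cD(X-X_k)\|_\infty^2 .
\end{equation}
\end{lemma}
\begin{proof}
Since $\|y_k\|_{p/(p-1)}=1$, Assumption~\ref{as:1} and H\"older's inequality give $\|w_k\|_1\le\|y_k\|_1\le M^{1/p}\le3$. Let $h=A\,\cD(X-X_k)$. Then $(A\,\cD(X)-b)_+\le|r_k+h|$ entrywise. The function $\frac12\|\cdot\|_p^2$ has gradient $\nu_ky_k$ at $r_k$. Its second derivative at $z\neq0$ in the direction $h$ is at most $(p-1)\|z\|_p^{2-p}\sum_i|z_i|^{p-2}h_i^2\le(p-1)\|h\|_p^2$. Therefore
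\[
\nu(X)^2\le\|r_k+h\|_p^2\le\nu_k^2+2\nu_k\inner{y_k}{h}+p\|h\|_p^2 .
\]
Finally, $\|h\|_p\le3\|h\|_\infty\le3\|\cD(X-X_k)\|_\infty$.
\end{proof}

\begin{lemma}\label{lem:descent}
If $\nu_k\le3$, then $\cD(X_k)\le4\cdot\one$. If, in addition, $X_{k+1}$ is generated, then
\begin{equation}\label{eq:descent}
\nu_{k+1}^2\le\nu_k^2-\frac{\theta^2\nu_k^4}{576p}.
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from Assumption~\ref{as:2}. If the test in Step~2 holds, let $t=\nu_k^2/(288p)\le1$. Then \eqref{eq:smooth} with $X=(1-t)X_k$ gives
\[
\nu_{k+1}^2\le\nu_k^2-t\nu_k^2+144pt^2=\nu_k^2-\nu_k^4/(576p).
\]
Otherwise, \eqref{eq:smooth} with $X=X_k+\hat\omega x_kx_k^\top$ and \eqref{eq:atom} give
\[
\nu_{k+1}^2\le\nu_k^2-2\hat\omega\theta\nu_k^2+9p\hat\omega^2=\nu_k^2-\theta^2\nu_k^4/(9p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cfw}]
(a) We have $\nu_0=\|(-b)_+\|_p\le3$, so the claim follows from the two lemmas by induction.

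(b) As long as $\nu_{k+1}>0$, relation \eqref{eq:descent} implies $\nu_{k+1}^{-2}\ge\nu_k^{-2}+\theta^2/(576p)$. Thus $\nu_T\le\eps$ if $X_T$ is generated. An output satisfies $\|r_k\|_\infty\le\nu_k\le\eps$.

(c) The vector $y_k\ge0$ has the same support as $r_k$, so $\inner{y_k}{A\,\cD(X_k)-b}=\nu_k$. Moreover, $\inner{y_k}{A\,\cD(X_*)-b}\le0$. Subtracting and using the failure of the test in Step~2, we get
\[
\inner{w_k}{\cD(X_*)}\le\inner{w_k}{\cD(X_k)}-\nu_k<-\nu_k/2 .\qedhere
\]
\end{proof}

\section{Lip-CFW Method}\label{sec:method}

This section implements Step~3 of the framework. Subsection~\ref{ss:desc} states the method and its complexity, and Subsection~\ref{ss:mainproof} contains the proof.

\subsection{Description of Lip-CFW and Main Theorem}\label{ss:desc}

The method has two subroutines, whose analyses are postponed to the appendices. The first changes variables so that the Lipschitz ball becomes comparable to a cube.

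\begin{proposition}\label{prop:frame}
There is an algorithm that takes $\tO(m)$ operations and reports failure with probability at most $\eta$. If it does not fail, it returns $\alpha\ge1$ and $F\in\R^{n\times N}$, with $\alpha=\tO(1)$, $N=\tO(n)$ and $\tO(1)$ nonzero entries in each row of $F$, such that $P:=BF$ satisfies:
\begin{itemize}
\item[(a)] every row of $P$ has $\ell_1$-norm at most $\alpha$;
\item[(b)] for every $X\succeq0$ with $\cD(X)\le\one$, there is $\Xi\succeq0$ with $\diag(\Xi)\le\one$ and $\diag(P\Xi P^\top)=\cD(X)$.
\end{itemize}
\end{proposition}

The second subroutine is the Gaussian proximal oracle (GPO).

\begin{proposition}\label{prop:gpo}
There is an absolute constant $c_0$ with the following property. Let $\delta\in(0,1]$, let $q\ge c_0\ln(2N/\delta)$ be an even integer, and set $\gamma:=10^{-11}q^{-3}$. Let $C$ be symmetric of order $N$ and let $d\in\R^N$ satisfy
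\begin{equation}\label{eq:Cd}
-\Diag(d)\preceq C\preceq\Diag(d),\qquad\textstyle\sum_jd_j=1,\qquad\min_jd_j\ge1/(2N).
\end{equation}
Then the following statements about GPO hold:
\begin{itemize}
\item[(a)] it uses $\mathcal O(q^3\delta^{-1/2})$ products with $C$ and $\mathcal O(Nq^4\delta^{-1/2})$ further operations;
\item[(b)] it either fails or returns $\xi$ with $\|\xi\|_\infty=1$ and $\xi^\top C\xi\ge\gamma\delta$;
\item[(c)] if some $\Xi\succeq0$ satisfies $\diag(\Xi)\le\one$ and $\inner C\Xi\ge\delta$, then it fails with probability at most $1/2$.
\end{itemize}
\end{proposition}

\begin{method}{Lip-CFW Method}
\textbf{Input}: an instance of \eqref{eq:P} and $\eps,\eta\in(0,1)$.

\noindent\textbf{Output}: a factor $U$ such that $UU^\top$ is an $\eps$-solution, or failure.
\begin{itemize}[leftmargin=2em]
\item[\bf0.] Compute $(\alpha,F,P)$ by Proposition~\ref{prop:frame} with $\eta/2$ in place of $\eta$, and \textbf{stop} if this fails. Let $q$ be the least even integer with $q\ge c_0\ln(24N\alpha^2/\eps)$. Set $\theta=\gamma/(2\alpha^2)$ and let $T$ be as in Theorem~\ref{thm:cfw}.
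\item[\bf1.] Run the CFW framework with $(a_k,\omega_k)=(\hat a,\hat\omega)$, and perform its Step~3 as follows:
\begin{itemize}[leftmargin=2.5em]
\item[\bf1.a)] Set $\delta=\nu_k/(12\alpha^2)$ and
\[
C=-\frac{P^\top\Diag(w_k)P}{6\alpha^2},\quad
\tilde d_j=\frac{\sum_e|(w_k)_e|\,|P_{ej}|}{6\alpha},\quad
d_j=\tilde d_j+\frac{1-\sum_i\tilde d_i}{N}.
\]
\item[\bf1.b)] Call GPO on $(C,d,\delta,q)$ up to $\lceil\log_2(2T/\eta)\rceil$ times. \textbf{If} a call returns $\xi$, set $x_k=F\xi/\alpha$. Otherwise, \textbf{stop} with failure.
\end{itemize}
\item[\bf2.] If the framework outputs $X_k$, return the matrix $U$ with columns $(\omega_i\prod_{i<l<k}a_l)^{1/2}x_i$, $0\le i<k$.
\end{itemize}
\end{method}

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{as:1} and~\ref{as:2}, the following statements about Lip-CFW hold:
\begin{itemize}
\item[(a)] it either fails or returns a matrix $U$ with $\tO(\eps^{-2})$ columns such that $UU^\top$ is an $\eps$-solution of \eqref{eq:P};
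\item[(b)] if \eqref{eq:P} is feasible, it fails with probability at most $\eta$;
\item[(c)] it performs $\tO\big(m\eps^{-5/2}+\nnz(A)\eps^{-2}\big)$ operations.
\end{itemize}
\end{theorem}

Neither $X_k$ nor $C$ is ever formed. The method keeps the vectors $x_k$ and updates $\cD(X_k)$ by linearity. The lengths affect the bounds only through the powers of $\log\Delta$ coming from Proposition~\ref{prop:frame}.

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:mainproof}

\begin{lemma}\label{lem:call}
Suppose that $\eps<\nu_k\le3$ and $\|w_k\|_1\le3$. Then the data in Step~1.a) satisfy the hypotheses of Proposition~\ref{prop:gpo}, and any $x_k$ found in Step~1.b) satisfies \eqref{eq:atom}.
\end{lemma}
\begin{proof}
We have $\eps/(12\alpha^2)\le\delta\le1/4$, so $q$ is large enough. Proposition~\ref{prop:frame}(a) gives $\sum_j\tilde d_j\le1/2$, and hence $d_j\ge1/(2N)$ and $\sum_jd_j=1$. By Cauchy--Schwarz, $(P\xi)_e^2\le\alpha\sum_j|P_{ej}|\xi_j^2$ for every $\xi$. Thus $|\xi^\top C\xi|\le\sum_j\tilde d_j\xi_j^2$, which proves \eqref{eq:Cd}. If GPO returns $\xi$, then $\cD(x_kx_k^\top)=(P\xi)^2/\alpha^2\le\one$ and
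\[
\inner{w_k}{\cD(x_kx_k^\top)}=-6\,\xi^\top C\xi\le-6\gamma\delta=-\theta\nu_k .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) By Lemma~\ref{lem:call}, Theorem~\ref{thm:cfw}(a) and induction, Step~1 is an instance of the CFW framework. Since $p$, $\alpha$ and $1/\gamma$ are $\tO(1)$, we have $T=\tO(\eps^{-2})$, and Theorem~\ref{thm:cfw}(b) applies.

(b) Let $X_*$ solve \eqref{eq:P}, and let $\Xi$ be given by Proposition~\ref{prop:frame}(b) for $X_*$. Whenever Step~1.a) is reached, Theorem~\ref{thm:cfw}(c) yields
\[
\inner C\Xi=-\inner{w_k}{\cD(X_*)}/(6\alpha^2)\ge\delta .
\]
By Proposition~\ref{prop:gpo}(c), each of the at most $T$ executions of Step~1.b) fails with conditional probability at most $\eta/(2T)$. Step~0 fails with probability at most $\eta/2$.

(c) Computing $d$, or a product with $C$, takes $\mathcal O(\nnz(P)+N)=\tO(m)$ operations. Hence Steps~1.a)--1.b) cost $\tO(m\eps^{-1/2})$ by Proposition~\ref{prop:gpo}(a). The rest of an iteration costs $\tO(\nnz(A))$, and Step~2 costs $\mathcal O(nT)$.
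\end{proof}

\section{Optimal Embeddings}\label{sec:app}

This section derives the two applications of Lip-CFW. They are stated in Subsection~\ref{ss:appstate} and proved in Subsection~\ref{ss:appproof}.

\subsection{Main Complexity Results}\label{ss:appstate}

\begin{theorem}\label{thm:dist}
Let $\eps,\eta\in(0,1)$. Consider $n$-point metric spaces $V$, given by their distance matrices, in which the largest distance is at most $\Delta$ times the smallest.
\begin{itemize}
\item[(a)] In $\tO(n^2\eps^{-5/2})$ operations one can find, with probability at least $1-\eta$, a map $f:V\to\R^r$ with $r=\tO(\eps^{-2})$ and distortion at most $(1+\eps)c_2(V)$.
\item[(b)] For $n\ge4$ and $\Delta\ge2$, an algorithm that achieves distortion at most $\frac54c_2(V)$ with probability at least $2/3$ on every input must read $n(n-1)/6$ distances in the worst case.
\end{itemize}
\end{theorem}

For a graph $G$ as in Subsection~\ref{ss:prob}, \emph{maximum variance unfolding} \cite{WS} is the problem
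\begin{equation}\label{eq:mvu}
\mathrm{OPT}:=\max\Big\{\sum_{u<v}\|U_u-U_v\|^2:\ \|U_u-U_v\|\le\ell_e\ \ \forall\,e=uv\in E\Big\}.
\end{equation}
By the duality theorem of \cite{SBXD}, $n/\mathrm{OPT}$ is the largest second eigenvalue of a Laplacian on $G$ whose edge weights $\mu\ge0$ satisfy $\sum_e\mu_e\ell_e^2\le1$. This is the rate of the fastest mixing Markov process on $G$.

\begin{theorem}\label{thm:mvu}
For $\eps,\eta\in(0,1)$, a feasible point of \eqref{eq:mvu} with value at least $(1-\eps)\mathrm{OPT}$ can be found with probability at least $1-\eta$ in $\tO(m\eps^{-5/2}+n\eps^{-9/2})$ operations.
\end{theorem}

\subsection{Proofs of Theorems~\ref{thm:dist} and~\ref{thm:mvu}}\label{ss:appproof}

We use Bourgain's theorem \cite{Bou}: there is an absolute constant $c_1>0$ such that every metric space with $n\ge2$ points has $c_2(V)^{-2}\ge\zeta_0:=c_1/\ln^2n$. It allows us to turn additive errors into relative ones.

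\begin{lemma}\label{lem:bisect}
Let $A_0\ge0$ have unit row sums, let
\[
\zeta_*:=\sup\{\zeta:\ \cD(X)\le\one,\ A_0\cD(X)\ge\zeta\one,\ X\succeq0\},
\]
and let $0<\eps'<\zeta_*$. Then $\mathcal O(\log(2/\eps'))$ runs of Lip-CFW with tolerance $\eps'$ give, with probability at least $1-\eta$, a factor $U$ with
\[
\cD(UU^\top)\le(1+\eps')\one,\qquad A_0\cD(UU^\top)\ge(\zeta_*-2\eps')\one .
\]
\end{lemma}
\begin{proof}
For each $\zeta\in[0,1]$, the constraints defining $\zeta_*$ form an instance of \eqref{eq:P}. Bisect $[\zeta_-,\zeta_+]=[0,1]$ until its length is at most $\eps'$, raising $\zeta_-$ after a success and lowering $\zeta_+$ after a failure. Divide $\eta$ among the runs. With probability at least $1-\eta$, no feasible instance fails, and then $\zeta_+\ge\zeta_*$. In that case the final $\zeta_-$ is at least $\zeta_*-\eps'>0$, so it comes from a successful run. Return the output of that run.
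\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
(a) Scale the smallest distance to one. Take the complete graph with $\ell_{uv}=\dist(u,v)$ and $A_0=I$. Then $\zeta_*=c_2(V)^{-2}\ge\zeta_0$ by \eqref{eq:llr}. Apply Lemma~\ref{lem:bisect} with $\eps'=\eps\zeta_0/8$. The squared distortion of $u\mapsto U_u$ is at most
\[
\frac{1+\eps'}{\zeta_*-2\eps'}\le\frac{1+\eps/8}{1-\eps/4}\,c_2(V)^2\le(1+\eps)\,c_2(V)^2 .
\]
The bounds on $r$ and on the time follow from Theorem~\ref{thm:main}, since $m$ and $\nnz(A)$ are $\mathcal O(n^2)$.

(b) Let $V_0$ have all distances equal to one, so that $c_2(V_0)=1$. Let $V_{uv}$ differ from $V_0$ only in that $\dist(u,v)=2$. Map the other points to a regular simplex of side one, whose squared circumradius is below $1/2$. Map $u$ and $v$ to heights $\pm1$ on a perpendicular axis through its center. This shows $c_2(V_{uv})\le\sqrt{3/2}$. A map with distortion at most $5/4$ on $V_0$ has distortion at least $8/5>\frac54\sqrt{3/2}$ on $V_{uv}$, so no output is acceptable for both inputs.

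If the algorithm reads at most $R$ distances, some pair $uv$ is read on input $V_0$ with probability at most $R/\binom n2$. The algorithm then errs on $V_{uv}$ with probability at least $2/3-R/\binom n2$. Hence $R\ge\binom n2/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mvu}]
Bourgain's theorem gives $\mathrm{OPT}\ge\zeta_0\sum_{u<v}\dist(u,v)^2$. Among $\lceil\log_2(3/\eta)\rceil$ uniformly random vertices, let $o$ minimize $\sum_v\dist(o,v)^2$. By Markov's inequality, with probability at least $1-\eta/3$,
\[
\textstyle\sum_v\dist(o,v)^2\le4\,\mathrm{OPT}/(n\zeta_0).
\]
Next, sample $\mathcal O(n\eps^{-2}\log(n/\eta))$ pairs uniformly and give them equal weights $\mu_e$ with total $\binom n2$. With probability at least $1-\eta/3$, their Laplacian lies between $1-\eps/8$ and $1+\eps/8$ times that of the complete graph \cite{SS,Tropp}. Then $\sum_{e=uv}\mu_e\|U_u-U_v\|^2$ is within these factors of the objective of \eqref{eq:mvu} for every $U$, and all weighted degrees are at most $2n$.

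Add each sampled pair $e=uv$ to $G$ with length $\ell_e=\dist(u,o)+\dist(o,v)\in[1,2n\Delta]$. The new constraints $\cD(X)_e\le1$ follow from the old ones. Over the sampled pairs,
\[
\Lambda:=\sum_e\mu_e\ell_e^2\le4n\sum_v\dist(o,v)^2\le16\,\mathrm{OPT}/\zeta_0 .
\]
Let $A_0$ be the single row with entries $\mu_e\ell_e^2/\Lambda$ on these pairs and zeros elsewhere. Then $\zeta_*\ge(1-\eps/8)\mathrm{OPT}/\Lambda\ge\zeta_0/32$. Apply Lemma~\ref{lem:bisect} with $\eps'=\eps\zeta_0/256\le\eps\zeta_*/8$ and failure probability $\eta/3$, and divide $U$ by $\sqrt{1+\eps'}$. The result is feasible and has value at least
\[
\frac{(1-\eps/8)(1-\eps/4)}{(1+\eps/8)^2}\,\mathrm{OPT}\ge(1-\eps)\mathrm{OPT}.
\]
The enlarged graph has $m+\tO(n\eps^{-2})$ edges, which gives the time bound.
\end{proof}

\section{Concluding remarks}\label{sec:end}

This paper shows that the least Euclidean distortion of a finite metric space can be approximated, together with an embedding, in nearly linear time. The conic step is what lets a weak search among Lipschitz functions replace an eigenvector computation and still reach any prescribed accuracy.

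The result is theoretical. The constants and logarithmic factors are large, and no experiments are reported. We do not know whether the exponent $5/2$ is optimal, and we have not removed the dependence on $\log\Delta$. Theorem~\ref{thm:mvu} gives the optimal mixing rate but not the edge weights that attain it. Other weight constraints, such as bounds on the weighted degrees, would need an analogue of Proposition~\ref{prop:frame}.

\appendix
\section{Multiscale Lipschitz Machinery}\label{app:frame}

This appendix proves Proposition~\ref{prop:frame}. Set
\[
H:=\lceil\log_2(n\Delta)\rceil,\qquad L:=\lceil3\ln(2nH/\eta)\rceil,\qquad s_k:=2^k .
\]

\subsection{Lipschitz partitions of unity}

\begin{lemma}\label{lem:pou}
There is an algorithm that takes $\tO(m)$ operations, reports failure with probability at most $\eta$, and otherwise returns probability vectors $\varphi^k(u)\in\R^V$, for $u\in V$ and $0\le k\le H$, such that:
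\begin{itemize}
\item[(a)] $\varphi^k(u)$ has at most $L$ nonzero entries, and $\varphi^k_z(u)>0$ implies $\dist(u,z)\le2Ls_k$;
\item[(b)] $\|\varphi^k(u)-\varphi^k(v)\|_1\le8L\dist(u,v)/s_k$ for all $u,v\in V$;
\item[(c)] $\varphi^0(u)$ is the point mass at $u$, and $\varphi^H(u)$ is the point mass at a fixed vertex $o$.
\end{itemize}
\end{lemma}
\begin{proof}
Define levels $0$ and $H$ by (c). They satisfy (a) and (b) because distinct vertices are at distance between $1$ and $n\Delta\le s_H$. For $0<k<H$, draw independent exponential variables $\beta_z$ of mean one and set
\begin{gather*}
\sigma_z(u)=\beta_z-\frac{\dist(u,z)}{s_k},\qquad
h_z(u)=\Big(\sigma_z(u)-\max_{z'}\sigma_{z'}(u)+1\Big)_+,\\
\varphi^k(u)=h(u)/\|h(u)\|_1 .
\end{gather*}
Report failure if some $\beta_z$ exceeds $L$, or if some $h(u)$ has more than $L$ nonzero entries.

Fix $u$ and suppose $n>L$. Condition on the set of centers with the $L$ largest scores $\sigma_z(u)$, and on the value $t$ of the next largest score. These $L$ scores are then independent. By memorylessness, each is below $t+1$ with probability at most $1-1/\mathrm e$. If $h(u)$ has more than $L$ nonzero entries, all of them are below $t+1$. This has probability at most $(1-1/\mathrm e)^L\le\mathrm e^{-L/3}$. Hence the total failure probability is at most $nH(\mathrm e^{-L}+\mathrm e^{-L/3})\le\eta$.

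Assume there is no failure. If $h_z(u)>0$, then $\sigma_z(u)>\sigma_u(u)-1\ge-1$. Thus $\dist(u,z)<(L+1)s_k$, which proves (a). Each $h_z$ is $(2/s_k)$-Lipschitz, so $\|h(u)-h(v)\|_1\le4L\dist(u,v)/s_k$. Since $\|h(u)\|_1\ge1$, normalizing at most doubles this bound, which proves (b).

It suffices to compute the $L+1$ best centers of each vertex; ties have probability zero. If $z'$ beats $z$ at a vertex of a shortest path from $z$ to $u$, then it also beats $z$ at $u$, by the triangle inequality. So a center that is among the $L+1$ best at $u$ is among the $L+1$ best along that whole path. These lists are therefore found by Dijkstra's algorithm started from all centers, with each vertex accepting and forwarding its first $L+1$ distinct centers. This takes $\tO(Lm)$ operations per level.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:frame}}

Index the columns of $F$ by the triples $j=(k,z,z')$ with $1\le k\le H$ such that $\varphi^{k-1}_z(u)\varphi^k_{z'}(u)>0$ for some $u$. Define $F$, and a matrix $R\in\R^{N\times n}$ used only in the analysis, by
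\[
F_{uj}:=3Ls_k\,\varphi^{k-1}_z(u)\,\varphi^k_{z'}(u),\qquad(Rx)_j:=\frac{x_z-x_{z'}}{3Ls_k}.
\]
By Lemma~\ref{lem:pou}(a), each row of $F$ has at most $HL^2$ nonzero entries, $N\le nHL^2$, and
\begin{equation}\label{eq:close}
\dist(z,z')\le2L(s_{k-1}+s_k)=3Ls_k .
\end{equation}

(a) The $\ell_1$-distance between two product distributions is at most the sum of the distances between their factors. So Lemma~\ref{lem:pou}(b) gives
\[
\sum_j|F_{uj}-F_{vj}|\le\sum_{k=1}^H3Ls_k\cdot8L\dist(u,v)\Big(\frac1{s_{k-1}}+\frac1{s_k}\Big)=72HL^2\dist(u,v).
\]
Since $\dist(u,v)\le\ell_e$ for $e=uv$, part (a) holds with $\alpha=72HL^2$.

(b) The vectors $\varphi^k(u)$ sum to one, so Lemma~\ref{lem:pou}(c) gives
\[
(FRx)_u=\sum_{k=1}^H\big(\inner{\varphi^{k-1}(u)}{x}-\inner{\varphi^k(u)}{x}\big)=x_u-x_o .
\]
Thus $PR=B$. Given $X=UU^\top$ with $\cD(X)\le\one$, let $\Xi=RXR^\top$. Then $P\Xi P^\top=BXB^\top$. Moreover, $\Xi_{jj}=\|U_z-U_{z'}\|^2/(3Ls_k)^2\le1$ by \eqref{eq:close}, because $u\mapsto U_u$ is $1$-Lipschitz. \qed

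\section{Gaussian Proximal Machinery}\label{app:gpo}

This appendix describes GPO and proves Proposition~\ref{prop:gpo}.

\subsection{GPO Method}

Let $K:=\Diag(d)^{-1/2}C\Diag(d)^{-1/2}$, so that $\|K\|\le1$ by \eqref{eq:Cd}. Set $\kappa:=10^6q^3$ and $\tau:=1/2000$. For $\rho>0$ and $x\in\R^N$, define
\[
t_j(x):=\frac{x_j}{\sqrt{\rho d_j}},\qquad\Psi_\rho(x):=\frac{\rho}{2q}\sum_jd_j\,t_j(x)^{2q}.
\]
The convex function $\Psi_\rho$ is a smooth substitute for a box constraint. It satisfies
\begin{equation}\label{eq:psi}
\inner{\nabla\Psi_\rho(x)}{x}=\rho\sum_jd_jt_j(x)^{2q},\qquad\nabla^2\Psi_\rho(x)=(2q-1)\Diag\big(t(x)^{2q-2}\big).
\end{equation}

\begin{method}{GPO Method}
\textbf{Input}: $(C,d,\delta,q)$ as in Proposition~\ref{prop:gpo}.
\begin{itemize}[leftmargin=2em]
\item[\bf0.] Set $\lambda=1$ and $S=0\in\R^{N\times N}$.
\item[\bf1.] \textbf{If} $\lambda\le\delta/2$, \textbf{stop} with failure. Otherwise, set $\rho=\kappa\lambda/\delta$ and $\bar Z=N$.
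\item[\bf2.] Draw $g\sim\mathcal N(0,I)$. \textbf{If} $\|g\|^2>2^q$, \textbf{stop} with failure. Otherwise, with
\begin{gather}
Q=\lambda(2\lambda I+S-K)^{-1},\qquad v=\bar Z^{-1/2}Q^{q/2}g,\notag\\
x=x(v):=\argmin_{x'}\Big\{\tfrac12\inner{x'}{Q^{-1}x'}+\Psi_\rho(x')-\inner v{x'}\Big\},\label{eq:prox}
\end{gather}
compute $\hat x$ with $\|\hat x-x\|\le4^{-q}$, and set $\hat t=t(\hat x)$.
\item[\bf3.] \textbf{If} $\hat x^\top K\hat x\ge\lambda\tau/2$ and $\|\hat t\|_\infty\le3$, output $\xi=\hat t/\|\hat t\|_\infty$ and \textbf{stop}.
\item[\bf4.] Set $S_{jj}\gets S_{jj}+\lambda(2q-1)\big(|\hat t_j|+\frac1{8q}\big)^{2q-2}$ for all $j$, and $\bar Z\gets\frac{599}{600}\bar Z$. \textbf{If} $\bar Z>(5/8)^q$, go to Step~2. Otherwise, set $\lambda\gets\lambda/2$ and go to Step~1.
\end{itemize}
\end{method}

A pass through Steps~2--4 is a \emph{round}, and the rounds with a common $\lambda$ form a \emph{stage}. A stage is \emph{regular} if $K-S\preceq\lambda I$ at its start. The first stage is regular. Since $S$ only increases, $0\prec Q\preceq I$ throughout a regular stage. The solver in Step~2 runs for the number of iterations fixed in Lemma~\ref{lem:solve}, and its accuracy is claimed only in regular stages.

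Each round tends either to produce a good vector or to lower the top of the spectrum of $K-S$, at a small cost in $\sum_jd_jS_{jj}$. The second outcome cannot persist if the matrix $\Xi$ of Proposition~\ref{prop:gpo}(c) exists.

We take $c_0$ so large that $q\ge c_0\ln(2N/\delta)$ implies
\begin{equation}\label{eq:q}
\begin{gathered}
1200N(3/5)^q\le(5/8)^q,\qquad q(15/16)^q\le\tfrac1{10},\qquad600q^2N2^{-q}\le\tfrac1{10},\\
\kappa/\delta\le4^q,\qquad2^{2-q}\le\delta\tau/4,\qquad4^{-q}\sqrt{2N}\le1/(8q),
\end{gathered}
\end{equation}
and that there are at most $q$ stages, each with at most $600q$ rounds. The last bound holds because $600\ln(N(8/5)^q)+1\le600q$ for large $c_0$. In every round we then have $1\le\rho\le4^q$, $\bar Z\ge2^{-q}$ and $\lambda>\delta/2$.

\subsection{Proof of Proposition~\ref{prop:gpo}}

\begin{lemma}\label{lem:solve}
In a regular stage, $\hat x$ can be computed in $\mathcal O(q^2\lambda^{-1/2})$ iterations, each using one product with $K$ and $\mathcal O(Nq)$ other operations.
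\end{lemma}
\begin{proof}
The matrix $\lambda Q^{-1}=2\lambda I+S-K$ dominates both $\lambda I$ and $S-I$. Combining these bounds with weights $1-\lambda/5$ and $\lambda/5$ gives the first inequality in
\[
(\lambda/5)(S+3I)\preceq\lambda Q^{-1}\preceq S+3I,
\]
and $\|K\|\le1$ gives the second. Multiply the objective of \eqref{eq:prox} by $\lambda$ and use the variables $(S+3I)^{1/2}x'$. It becomes a $1$-smooth, $(\lambda/5)$-strongly convex quadratic plus a separable convex function. The gap at the origin is at most $\|v\|^2=2^{\mathcal O(q)}$.

For such a problem, the accelerated proximal gradient method reaches a gap of $2^{-\mathcal O(q)}$ in $\mathcal O(q\lambda^{-1/2})$ iterations, provided that each proximal step has objective error $2^{-\mathcal O(q)}$ with a larger constant \cite[Proposition~4]{SLB}. A proximal step consists of $N$ monotone scalar equations, and $\mathcal O(q)$ bisections solve each to this accuracy. Strong convexity turns the gap into a distance bound.

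The same routine with $\Psi_\rho$ replaced by zero applies $Q$ to a vector, so $q/2$ runs approximate $v$ and one more run approximates $x$. The errors add, up to the factor $\bar Z^{-1/2}\le2^{q/2}$, because $Q$ and $x(\cdot)$ are nonexpansive.
\end{proof}

In a regular stage, $v$ and $x$ are defined for every $g$. The optimality condition of \eqref{eq:prox} is
\begin{equation}\label{eq:opt}
Q^{-1}x+\nabla\Psi_\rho(x)=v .
\end{equation}
By the inverse function theorem, $x(\cdot)$ is continuously differentiable with Jacobian
\[
J=\big(Q^{-1}+\nabla^2\Psi_\rho(x)\big)^{-1},\qquad0\prec J\preceq Q .
\]
Define $\Gamma:=\inner vx-\|v\|^2/2$.

\begin{lemma}\label{lem:round}
In every round of a regular stage:
\begin{itemize}
\item[(a)] $\Gamma\le\|v\|^2/2$, and if $\Gamma>\tau$, then GPO stops in this round;
\item[(b)] if Step~4 is reached, then the updated matrix $S^+$ satisfies $\lambda(2\lambda I+S^+-K)^{-1}\preceq J$ and
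\[
\textstyle\sum_jd_j(S^+_{jj}-S_{jj})\le22q\delta(1+\|v\|^2)/\kappa .
\]
\end{itemize}
\end{lemma}
\begin{proof}
Write $t=t(x)$. Taking the inner product of \eqref{eq:opt} with $x$ and using \eqref{eq:psi}, we get
\begin{equation}\label{eq:energy}
\inner x{Q^{-1}x}+\rho\sum_jd_jt_j^{2q}=\inner vx .
\end{equation}
Since $Q^{-1}\succeq I$, this gives $\|x\|\le\|v\|$ and $\inner vx\le\|v\|^2$. In particular, $\Gamma\le\|v\|^2/2$. If GPO does not fail in Step~2, then $\|v\|^2\le4^q$, and \eqref{eq:q} gives $\|\hat t-t\|_\infty\le1/(8q)$.

(a) Suppose that $\Gamma>\tau$ and that GPO does not fail in Step~2. By \eqref{eq:energy} and $\|x-v/2\|^2\ge0$,
\[
x^\top Kx\ge x^\top(K-S)x=\lambda\big(2\|x\|^2-\inner x{Q^{-1}x}\big)\ge\lambda\big(2\|x\|^2-\inner vx\big)\ge\lambda\Gamma .
\]
Moreover, $|\hat x^\top K\hat x-x^\top Kx|\le4^{-q}(2^{q+1}+1)\le\delta\tau/4\le\lambda\tau/2$. Hence $\hat x^\top K\hat x\ge\lambda\tau/2$. Relation \eqref{eq:energy} also gives $t_j^{2q}\le2N4^q\le8^q$, so $\|\hat t\|_\infty\le\sqrt8+1/(8q)\le3$. Thus GPO stops in Step~3.

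(b) We have $|t_j|\le|\hat t_j|+1/(8q)\le|t_j|+1/(4q)$. The first inequality and \eqref{eq:psi} give $S^+-S\succeq\lambda\nabla^2\Psi_\rho(x)$, which proves the first claim. Let $a=(1+\|v\|^2)/\rho$. Then $\sum_jd_jt_j^{2q}\le a$ by \eqref{eq:energy}, and $a^{1/(2q)}\ge1/2$ since $\rho\le4^q$. Jensen's and Minkowski's inequalities for the probability vector $d$ yield
\[
\sum_jd_j\Big(|t_j|+\frac1{4q}\Big)^{2q-2}\le\Big(a^{1/(2q)}\Big(1+\frac1{2q}\Big)\Big)^{2q-2}\le\mathrm e\,a^{1-1/q}\le11a .
\]
Multiplying by $2q\lambda$ and using $\lambda/\rho=\delta/\kappa$ proves the second claim.
\end{proof}

The update of $S$ depends on a single sample $v$. The next lemma shows that it nevertheless lowers a trace potential. Let $Z:=\tr Q^q$ while GPO is running, and $Z:=0$ once it has stopped.

\begin{lemma}\label{lem:pot}
Conditionally on the start of a regular stage, $\E Z\le\bar Z$ after any fixed number of its rounds, where $\bar Z$ follows its deterministic schedule.
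\end{lemma}
\begin{proof}
Initially $Z\le N=\bar Z$. Condition on the history before a round in which GPO is still running, and let $Z^+$ be the potential after that round, with the same $\lambda$. By Lemma~\ref{lem:round}(b) and the monotonicity of eigenvalues, $Z^+\le\tr J^q\le Z$. We claim that
\begin{equation}\label{eq:contract}
\E Z^+\le\Big(1-\frac1{300}\Big)Z+\frac{\bar Z}{600}.
\end{equation}
If $\Pr(\Gamma>\tau)\ge1/300$, this follows from Lemma~\ref{lem:round}(a). So assume that $\Pr(\Gamma>\tau)<1/300$.

The vector $v$ is centered Gaussian with covariance $\Sigma=Q^q/\bar Z$, and $\E\|v\|^4\le3(\tr\Sigma)^2$. By Lemma~\ref{lem:round}(a) and Cauchy--Schwarz,
\[
\E\Gamma\le\tau+\tfrac12\sqrt{3/300}\,\tr\Sigma=\tau+\tfrac1{20}\tr\Sigma .
\]
Since $x(\cdot)$ has a bounded continuous Jacobian, Gaussian integration by parts \cite{Stein} gives $\E\inner v{x(v)}=\E\tr(\Sigma J)$. Therefore
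\begin{equation}\label{eq:stein}
\E\tr(Q^qJ)=\bar Z\Big(\tfrac12\tr\Sigma+\E\Gamma\Big)\le\tfrac{11}{20}Z+\tau\bar Z .
\end{equation}
Let $e_i$ be orthonormal eigenvectors of $J$ with eigenvalues $\mu_i$. Jensen's inequality and $J\preceq Q$ give $e_i^\top Q^qe_i\ge(e_i^\top Qe_i)^q\ge\mu_i^q$. Hence $\tr J^{q+1}\le\tr(Q^qJ)$. Also, $\mu^q\le(3/5)^q+\frac53\mu^{q+1}$ for all $\mu\ge0$. Combining these facts with \eqref{eq:stein}, \eqref{eq:q} and $\bar Z>(5/8)^q$, we obtain
\[
\E Z^+\le N(3/5)^q+\tfrac53\,\E\tr(Q^qJ)\le\frac{\bar Z}{1200}+\frac{11}{12}Z+\frac{\bar Z}{1200}.
\]
This proves \eqref{eq:contract}, which holds trivially if GPO has already stopped. Thus $\E Z\le\bar Z$ implies $\E Z^+\le\frac{599}{600}\bar Z$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gpo}]
(a) Sum the bound of Lemma~\ref{lem:solve} over the at most $600q$ rounds of a stage and over $\lambda=1,1/2,\ldots$ with $\lambda>\delta/2$.

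(b) An output of Step~3 satisfies
\[
\xi^\top C\xi=\frac{\hat x^\top K\hat x}{\rho\|\hat t\|_\infty^2}\ge\frac{\lambda\tau}{18\rho}=\frac{\tau\delta}{18\kappa}\ge\gamma\delta .
\]

(c) Consider the following three events:
\begin{enumerate}[label=(E\arabic*),leftmargin=3em,itemsep=0pt]
\item GPO fails in Step~2;
\item some regular stage is completed with $Z>(2/3)^q$;
\item the increments of $\sum_jd_jS_{jj}$ made in regular stages total at least $\delta/2$.
\end{enumerate}
By Markov's inequality and \eqref{eq:q}, (E1) has probability at most $600q^2N2^{-q}\le1/10$. A stage ends with $\bar Z\le(5/8)^q$, so by Lemma~\ref{lem:pot}, (E2) has probability at most $q(15/16)^q\le1/10$. Given the history, $\E\|v\|^2=Z/\bar Z$ in a round that is performed. Lemmas~\ref{lem:round}(b) and~\ref{lem:pot} therefore bound the expected increment in each round of a regular stage by $44q\delta/\kappa$. The expected total is at most $600q^2\cdot44q\delta/\kappa\le\delta/20$, so (E3) has probability at most $1/10$.

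Suppose that GPO fails and that neither (E1) nor (E2) occurs. A regular stage that ends with $Z\le(2/3)^q$ has $Q\preceq\frac23I$, that is, $K-S\preceq(\lambda/2)I$. Hence all stages are regular, and the final $S$ satisfies $K-S\preceq(\delta/2)I$. The matrix $Y=\Diag(d)^{1/2}\Xi\Diag(d)^{1/2}\succeq0$ has $\diag(Y)\le d$ and $\tr Y\le1$. Thus
\[
\delta\le\inner C\Xi=\inner KY\le\frac\delta2+\sum_jd_jS_{jj},
\]
and (E3) occurs. It follows that GPO fails with probability at most $3/10$.
\end{proof}

\end{document}
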